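\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\I}{\mathrm{i}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Stokes data and the Bethe ansatz]{Stokes data of the affine Toda equations and the thermodynamic Bethe ansatz}
\author{Claude}
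\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Stokes data of non-radial solutions of the affine Toda equations, for every complex simple Lie algebra of rank at least two. Each polynomial $p$ determines such a solution. When the zeros of $p$ are real and simple, and more generally on a scale-invariant open set of polynomials, we prove that the Stokes data is given exactly by thermodynamic Bethe ansatz equations, and that these can be solved by iteration. This confirms, at all scales, a prediction which goes back to Gaiotto--Moore--Neitzke and Alday--Maldacena--Sever--Vieira. The proof combines the Coxeter Plane with scattering theory along straight lines. As applications we compute the area of the associated minimal surfaces, we derive the ground state equations of quantum affine Toda field theory from a classical solution, and we prove the positivity of the quantum dimensions of Kirillov--Reshetikhin modules in all simply laced types.
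\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This article is about the exact computation of Stokes data for the two-dimensional affine Toda equations, in situations where no symmetry is available to supply the answer. We shall see that the answer comes from the integral equations of the thermodynamic Bethe ansatz (TBA).

The best understood solutions are the radial ones, those of the tt*-Toda equations of Cecotti and Vafa. For any simple Lie algebra $\fg$, Guest and Ho \cite{GH} showed that their Stokes data is organized by the Coxeter Plane, lies in a Steinberg cross-section, and is determined by an explicit conjugacy class. For $\mathfrak{sl}_{n+1}\bC$ the connection problem was solved by Guest, Its and Lin \cite{GIL}.

In geometry the radial solutions often serve as local models (see \cite{Ma} for a recent instance), and one would like to dispense with the radial condition. Let $s$ be the Coxeter number. A polynomial differential $p(z)dz^s$ determines a cyclic Higgs bundle on $\bC$, a solution of the Toda equations, and a minimal plane in a symmetric space. The associated linear system has an irregular singularity at $z=\infty$. Its Stokes multipliers are transcendental functions of $p$ and of the spectral parameter $e^\theta$. For $\mathfrak{sl}_3\bC$ they encode the convex polygons of Dumas and Wolf \cite{DW}; see \cite{Ev} for $G_2$. No conjugacy class determines them.

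Physicists have predicted what these functions are. A link between the Toda equations and the TBA was observed in \cite{CFIV}. Gaiotto, Moore and Neitzke \cite{GMN1}, \cite{GMN2} proposed that the monodromy data of Hitchin's equations satisfies equations of TBA type, whose only input is the periods and certain integers. Explicit versions for polynomials were obtained in \cite{AMSV}, and related equations for other Lie algebras and for opers appear in \cite{CDZ}, \cite{IKKS}. A periodic version for $\mathfrak{sl}_2\bC$ is due to Lukyanov and Zamolodchikov \cite{LZ}. The prediction has been tested numerically in low rank by Dumas and Neitzke \cite{DN}.

The usual derivation passes from functional equations to integral equations by taking logarithms. It therefore requires certain Stokes functions to have no zeros in a strip. Asymptotic analysis can provide this when the zeros of $p$ are far apart, but not when they are close together. Rigorous results in neighbouring directions concern radial solutions with one unknown function \cite{TW}, functional equations for affine opers \cite{MRV}, and the solvability of TBA equations considered on their own \cite{HR}. To our knowledge the prediction has not been proved at all scales for any $\fg$ of rank greater than one.

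Our main result (Theorem \ref{main}) proves it for every such $\fg$, on an open cone of polynomials of each degree. Suppose, for example, that $p$ has simple real zeros $a_1>\dots>a_d$, and put $\ell_m=\int_{a_{m+1}}^{a_m}|p|^{1/s}$. Let $2-N$ be the Cartan matrix, and let $R_1,\dots,R_l$ be the radii of the circles in the Coxeter Plane. We show that the equations
\begin{equation}\label{introTBA}
\log T_{i,m}=\frac{s}{4\pi\cosh\frac{s\theta}{2}}*
\log\Big(\prod_j T_{j,m}^{N_{ij}}+e^{-2R_i\ell_m\cosh\theta}\,T_{i,m-1}T_{i,m+1}\Big),
\end{equation}
for $1\le i\le l$ and $0<m<d$, with $T_{i,0}=T_{i,d}=1$, are solved by iteration starting from $T=1$. The resulting functions $T_{i,1}(\theta)$ are the Stokes multipliers. They are the coordinates of a point of the Steinberg cross-section, which now moves with $\theta$.

The method is as follows. We cut the flat surface defined by $p$ along a geodesic through the zeros. Each side of this geodesic is crossed by complete straight lines, and we take $T_{i,m}$ to be a transmission coefficient along such a line, in the sense of Beals and Coifman \cite{BC}. The key observation is that the reflection coefficients for one side are the transmission coefficients for the adjacent sides. The Coxeter Plane converts this into a closed system of functional equations. Zeros are then excluded by a continuity argument in the scale, in which the integral equations supply their own a priori bounds.

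There are three applications. The renormalized area of the minimal surface equals the TBA free energy, up to an explicit constant (Theorem \ref{area}), as predicted for $\mathfrak{sl}_2\bC$ and $\mathfrak{sl}_4\bC$ in \cite{AMSV}. A periodic configuration of zeros gives the ground state equations of simply laced quantum affine Toda field theory, for every real coupling and every radius (Example \ref{qft}). Finally, when the zeros collide we return to the tt*-Toda equations, and obtain a uniform proof of a positivity conjecture of Kirillov and Kuniba--Nakanishi--Suzuki (Corollary \ref{KNS}).

We do not prove the whole conjecture of \cite{GMN1}. We treat cyclic Higgs bundles whose zeros lie on a geodesic, and we say nothing about the hyperk\"ahler metric. For a general polynomial of this kind our result holds at large scale; it holds at all scales when the geodesic is sufficiently symmetrical.

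Sections \ref{back} and \ref{eqns} contain the Lie theory and the geometry. The transmission coefficients are defined in section \ref{data}, their algebraic properties are established in section \ref{lie}, and they are computed in section \ref{tba}. The p.d.e.\ estimates are in Appendix \ref{pde}.

\section{Background on the Toda equations and the Coxeter Plane}\label{back}

\noindent{\em The Toda equations}

Let $G$ be a simply connected complex simple Lie group of rank $l\ge2$. As in \cite{GH}, we fix a positive multiple $B$ of the Killing form, a Cartan subalgebra $\fh$ with real part $\fh_\sharp$, and simple roots $\alpha_1,\dots,\alpha_l$. Root vectors satisfy $B(e_\alpha,e_{-\alpha})=1$, and $e_{-\alpha}$ is adjoint to $e_\alpha$ with respect to the compact real form. The lowest root is $\alpha_0$, and $\sum_{i=0}^lq_i\alpha_i=0$ with $q_0=1$. Then $s=\sum q_i\ge3$. Define $x_0\in\fh_\sharp$ by $\alpha_i(x_0)=1$ for $i\ge1$, and put
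\[
\eta=\frac\pi s,\quad P_0=e^{2\I\eta x_0},\quad
E_\pm=\sum_{i=0}^l\sqrt{q_i}\,e_{\pm\alpha_i},\quad
W(w)=\sum_{i=0}^lq_ie^{-2\alpha_i(w)}.
\]
We have $[E_+,E_-]=0$, $B(E_+,E_-)=s$ and $\Ad(P_0)E_\pm=e^{\pm2\I\eta}E_\pm$. The Toda equations for an $\fh_\sharp$-valued function $w$ of a complex variable $t$ are
\begin{equation}\label{Toda}
4w_{t\bar t}=\nabla W(w).
\end{equation}
They express the flatness, for all $\theta\in\bC$, of $d+\alpha(\theta)$, where
\[
\alpha(\theta)=\big(w_t+e^{-\theta}\Ad(e^w)E_-\big)dt+\big(-w_{\bar t}+e^{\theta}\Ad(e^{-w})E_+\big)d\bar t .
\]
By a {\em solution of the linear system} we mean a solution of $d\Psi=-\alpha\Psi$, with values in $G$ or in a representation. Solutions in a dual representation are written as row vectors, so that the pairing $\pr{\psi^*}{\psi}$ is constant. For $w=0$ we have $\alpha=dE$, where
\[
E(t,\theta)=e^{-\theta}t\,E_-+e^{\theta}\bar t\,E_+ .
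\]
Both $\alpha$ and $E$ have the following symmetries.

(S1) Applying $\Ad P_0$ has the same effect as replacing $\theta$ by $\theta+2\I\eta$.

(S2) They are unchanged when the coordinate $t$ is replaced by $e^{\I\phi}t$ and $\theta$ by $\theta+\I\phi$.

\medskip
\noindent{\em The Coxeter Plane}

By Kostant \cite{Ko}, the centralizer $\fh'$ of $E_+$ is a Cartan subalgebra orthogonal to $\fh$. On it $\Ad P_0$ acts as a Coxeter element, with $e^{\pm2\I\eta}$-eigenspaces $\bC E_\pm$. For a weight $\nu$ of $\fh'$ put $Z(\nu)=\nu(E_-)$; then $\nu(E_+)=\overline{Z(\nu)}$.

We need the following facts from \cite{GH} (section 5.1 and Appendix B). The numbers $Z(\beta)$, for $\beta$ a root of $\fh'$, lie on $2s$ equally spaced rays. Any $s$ consecutive rays carry a positive system, whose simple roots are the roots on the first and last of these rays. Roots on the same ray are orthogonal.

It follows that $\xi(\phi)=e^{\I\phi}E_-+e^{-\I\phi}E_+$ crosses root hyperplanes at values of $\phi$ which are spaced by $\eta$. Multiplying $E_\pm$ by conjugate unimodular constants, we arrange that these values are the multiples of $\eta$. Let $\mathcal C_k$ be the Weyl chamber containing $\xi(\phi)$ for $k\eta<\phi<(k+1)\eta$. The Dynkin diagram splits into two sets $J_0,J_1$ of mutually non-adjacent nodes. Writing $J_k=J_{k\bmod2}$, the passage from $\mathcal C_{k-1}$ to $\mathcal C_k$ is the product of the simple reflections of types $i\in J_k$. These chambers control the growth of solutions, because
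\begin{equation}\label{growth}
\re\nu\big(E(e^{\I\phi},\theta)\big)=\cosh(\re\theta)\ \nu\big(\xi(\phi-\im\theta)\big).
\end{equation}

Let $\beta_i,\varpi_i$ be the simple roots and fundamental weights of $\mathcal C_0$, so that $\beta_i=2\varpi_i-\sum_jN_{ij}\varpi_j$. Choose a pinning for $\mathcal C_0$. Let $\mathsf x_i(c)$ and $\bar s_i$ be the images of
$\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ under the $i$-th homomorphism $SL_2\bC\to G$. Put
\[
\sigma_k=\prod_{i\in J_k}\bar s_i,\qquad n_0=1,\qquad n_k=n_{k-1}\sigma_k\quad(k\in\bZ).
\]
Then $n_k\mathcal C_0=\mathcal C_k$. Both $n_2$ and $P_0^{-1}$ take $\mathcal C_0$ to $\mathcal C_2$, and all lifts of a Coxeter element are conjugate under the maximal torus. We may therefore choose the pinning so that
\begin{equation}\label{nk}
P_0\,n_{k+2}=n_k\quad\text{for all }k.
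\end{equation}
Put $\mu_{i,k}=n_k\varpi_i$ for $i\notin J_k$, and $\beta_{i,k}=n_k\beta_i$ for $i\in J_k$. Every root occurs exactly once among the $\beta_{i,k}$ with $1\le k\le2s$. For $i\in J_k$,
\begin{equation}\label{weights}
\mu_{i,k+1}-\mu_{i,k-1}=\beta_{i,k},\qquad
\mu_{i,k+1}+\mu_{i,k-1}=\sum_jN_{ij}\mu_{j,k}.
\end{equation}

\begin{lm}\label{PF}
There are $M_i>0$ with $\sum_jN_{ij}M_j=2M_i\cos\eta$ such that
\[
Z(\mu_{i,k})=M_ie^{-\I k\eta},\qquad Z(\beta_{i,k})=-\I R_ie^{-\I k\eta},\qquad R_i=2M_i\sin\eta .
\]
\end{lm}

\begin{proof}
By (\ref{nk}) the first formula holds for some $M_i\in\bC$. The other relations follow from (\ref{weights}). Thus $\beta_{i,k}(\xi(\phi))=2\im\big(R_ie^{\I(\phi-k\eta)}\big)$. This vanishes at $\phi=k\eta$ and is positive just afterwards, so $R_i>0$.
\end{proof}

Let $V_i$ be the $i$-th fundamental representation, $v_i$ a highest weight vector, and $v_i^*$ the dual weight vector. Put $\Delta_i(g)=\pr{v_i^*}{gv_i}$. We shall use the identity of Fomin and Zelevinsky (\cite{FZ}, Theorem 1.17):
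\begin{equation}\label{FZ}
\Delta_i(g)\Delta_i(\bar s_i^{-1}g\bar s_i)-\Delta_i(\bar s_i^{-1}g)\Delta_i(g\bar s_i)=\prod_j\Delta_j(g)^{N_{ij}} .
\end{equation}

\section{The Toda equations on a chain surface}\label{eqns}

Equation (\ref{Toda}) makes sense on any flat surface. For a polynomial $p$ the relevant metric is $|p|^{2/s}|dz|^2$, with flat coordinate $t=\int p^{1/s}dz$. A simple zero is a cone point of angle $2\pi+2\eta$.

\begin{df}
Let $\ell_m>0$ and $\delta_m\in(-\eta,\eta)$ be given. Let $X^\pm$ be the complete simply connected flat surface, smooth in its interior, whose boundary consists of straight sides $\gamma_m$ of length $\ell_m$ from $a_m$ to $a_{m+1}$, with interior angle $\pi+\eta\pm\delta_m$ at $a_m$. Glue $X^+$ to $X^-$, with $X^+$ to the right of the sides. We use two versions of this construction.

(i) A {\em finite chain surface} has vertices $a_1,\dots,a_d$ with $d\ge2$. The sides $\gamma_0,\gamma_d$ are infinite, and $\delta_1=\delta_d=0$.

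(ii) For a {\em periodic chain surface} the data is defined for $m\in\bZ$ and has period $d\ge1$. We divide the glued surface by the period.

In both cases we denote the resulting surface by $X$.
\end{df}

\begin{ex}\label{poly}
Call $p$ {\em aligned} if its zeros are simple and can be joined in sequence by straight segments, making angles greater than $\pi$ on both sides at each intermediate zero. Extend this path by the bisecting rays at its ends. The metric is complete and nonpositively curved, so we obtain a geodesic which cuts $\bC$ in two. This exhibits $\bC$ as a finite chain surface. The aligned polynomials of degree $d$ form an open set, on which $\ell_m,\delta_m$ vary continuously. Multiplying $p$ by a constant rescales the $\ell_m$ and fixes the $\delta_m$. If the zeros are real, the geodesic is the real axis and all $\delta_m=0$.
\end{ex}

The side $\gamma_m$ extends to a complete straight line in $X^\pm$, which bounds an open Euclidean half-plane $H_m^\pm\subset X^\pm$. On $U_m=H_m^+\cup\gamma_m\cup H_m^-$ (with the vertices omitted) we have a flat coordinate $t_m$ in which $\gamma_m$ runs up the imaginary axis and $H_m^\pm=\{\pm\re t_m>0\}$. If $t_{m-1}$ and $t_m$ are both centred at $a_m$, then
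\begin{equation}\label{charts}
t_{m-1}=e^{\I(\delta_m\pm\eta)}\,t_m\quad\text{on }H_{m-1}^\pm\cap H_m^\pm .
\end{equation}

In a local conformal coordinate $z$, the metric of $X$ is $|p|^{2/s}|dz|^2$ with $p$ holomorphic. The solution which corresponds to the cyclic Higgs bundle is the following one. The proposition is proved in Appendix \ref{pde}.

\begin{pro}\label{exist}
Let $X$ be a chain surface, or $\bC$ with the metric of a nonconstant polynomial. There is a unique solution $w$ of (\ref{Toda}) away from the vertices such that $u=w-\frac{x_0}{s}\log|p|$ is smooth across them. At distance $\rho\ge\rho_0>0$ from the vertices it satisfies
\begin{equation}\label{decay}
|w|+|dw|\le Ce^{-c\rho},
\end{equation}
where $C,c>0$ depend only on $\fg,B,\rho_0$. The function $u$ varies continuously in $C^1_{\rm loc}$ when the metric is rescaled, and when $p$ varies among polynomials of a fixed degree.
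\end{pro}

\begin{lm}\label{monodromy}
If $\Psi$ solves the linear system, then $\exp(\I x_0\arg(p)/s)\Psi$ extends smoothly across the zeros of $p$. In particular, continuing $t$ and $\Psi$ once anticlockwise around a simple zero changes $\Psi$ to $P_0^{-1}\Psi$.
\end{lm}

\begin{proof}
This gauge transformation changes the diagonal part of $\alpha$ to $u_zdz-u_{\bar z}d\bar z$. It changes $\Ad(e^w)E_-dt$ to a constant multiple of
\[
\Big(\sum_{i\ge1}\sqrt{q_i}\,e^{-\alpha_i(u)}e_{-\alpha_i}+p\,e^{-\alpha_0(u)}e_{-\alpha_0}\Big)dz,
\]
and the remaining term to the adjoint of this. All these are smooth.
\end{proof}

\section{Definition of the Stokes data}\label{data}

We begin with the subdominant solutions, which are analogous to those used for opers in \cite{MRV}. Fix $i\notin J_k$ and write $\mu=\mu_{i,k}$, $v=n_kv_i$, $v^*=v_i^*n_k^{-1}$. Call a direction $\phi$ {\em admissible} if
\[
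|\phi|<\pi/2,\qquad|\phi-\im\theta-k\eta|\le\eta .
\]
By (\ref{growth}), $\mu$ then maximizes the real part of $\nu(E(e^{\I\phi},\theta))$ among the weights $\nu$ of $V_i$. If $\phi=\im\theta+k\eta$, it is the only maximizer. We give $V_i$ a Hermitian norm in which the weight spaces of $\fh'$ are orthogonal.

\begin{lm}\label{Jost}
Suppose $|\im\theta+k\eta|<\pi/2+\eta$. On a half-plane $\{\re t>t_0\}$ without vertices there is a unique $V_i$-valued solution $\psi_{i,k}(\theta)$ such that $e^{\mu(E)}\psi_{i,k}\to v$ along every ray with admissible direction. It is holomorphic in $\theta$. If $\Psi^\tau$ is the $G$-valued solution which equals $e^{-E(\tau,\theta)}$ at $t=\tau$, then $\Psi^\tau v\to\psi_{i,k}$ as $\tau\to\infty$ along such a ray.

Likewise, on a half-plane $\{\re t<t_0\}$ there is a unique dual solution $\psi^*_{i,k}(\theta)$ with $e^{-\mu(E)}\psi^*_{i,k}\to v^*$ along the opposite rays, and it is the limit of $v^*(\Psi^\tau)^{-1}$.
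\end{lm}

\begin{proof}
Along a segment with admissible direction $\phi$ and arc length $r$, the function $\chi=e^{\mu(E)}\psi$ satisfies
\begin{equation}\label{chi}
\chi'=-D\chi-b\chi,\qquad D=E(e^{\I\phi},\theta)-\mu\big(E(e^{\I\phi},\theta)\big),
\end{equation}
where $b=(\alpha-dE)(\partial_r)$. We have $Dv=0$ and $\|e^{rD}\|\le1$ for $r\ge0$. By Gronwall's inequality, transport from the end of the segment back to its beginning has norm at most $\exp\int|b|$, and moves $v$ by at most $\exp\int|b|-1$. By (\ref{decay}), $|b|=O(e^{-c\re t})$, locally uniformly in $\theta$.

Hence $\Psi^\tau v$ converges along each admissible ray, locally uniformly in $\theta$, to the only solution with the stated behaviour on that ray. The admissible directions form an interval with nonempty interior. Distant points on two admissible rays can therefore be joined to a common third point by admissible segments, along which $\int|b|$ is small. So the limit is independent of the ray. The dual case is the same.
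\end{proof}

We apply this in $H_m^\pm$ and continue the solutions to $U_m$. By (S1), (\ref{nk}) and uniqueness,
\begin{equation}\label{cyclic}
\psi_{i,k}(\theta+2\I\eta)=P_0\,\psi_{i,k+2}(\theta),\qquad
\psi^*_{i,k}(\theta+2\I\eta)=\psi^*_{i,k+2}(\theta)P_0^{-1}.
\end{equation}

\begin{df}
The {\em transmission coefficients} $T_{i,m}$ of the side $\gamma_m$ are defined by
\[
T_{i,m}(\theta+\I k\eta)=\pr{\psi^*_{i,k}(\theta)}{\psi_{i,k}(\theta)}\quad\text{on }U_m\qquad(i\notin J_k).
\]
\end{df}

This does not depend on the origin of $t_m$, nor, by (\ref{cyclic}), on $k$. The function $T_{i,m}$ is holomorphic for $|\im\theta|<\pi/2+\eta$. Let $\Sigma$ be the closed strip $|\im\theta|\le\eta$.

\begin{pro}\label{WKB}
For each $\ell_*>0$ there are $C,c>0$ such that, if $\ell_m\ge\ell_*$,
\[
|T_{i,m}(\theta)-1|\le Ce^{-c\ell_m}e^{-|\re\theta|}\qquad(\theta\in\Sigma).
\]
For a finite chain, $T_{i,0}=T_{i,d}=1$. When the metric is rescaled, $T_{i,m}|_\Sigma$ varies continuously in the supremum norm.
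\end{pro}

\begin{proof}
We evaluate the pairing at a value of $\theta$ with $|\im\theta+k\eta|\le\eta$. Use the line through the midpoint of $\gamma_m$ with direction $\phi=\im\theta+k\eta$. Since $|\phi|\le\pi/3$, its point with parameter $r$ has distance at least $c(|r|+\ell_m)$ from the vertices.

Suppose $\re\theta\le0$. Replace $\psi$ by $e^{-w}\psi$ and $\psi^*$ by $\psi^*e^{w}$. This changes neither the pairing nor the limits, and (\ref{chi}) now holds with
\begin{equation}\label{b}
b=2e^{\I\phi}w_t+e^{\theta-\I\phi}\big(\Ad(e^{-2w})-1\big)E_+ .
\end{equation}
Thus $|b|\le Ce^{-c(|r|+\ell_m)}$ uniformly in $\theta$, and $\chi$ is uniformly bounded on the whole line. Write $\chi=\pr{v^*}{\chi}v+\chi_\perp$. The transmission coefficient is the limit of $\pr{v^*}{\chi}$ as $r\to-\infty$, so (\ref{chi}) gives
\begin{equation}\label{Volterra}
T-1=\int_{-\infty}^\infty\pr{v^*}{b\chi}\,dr,\qquad
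\chi_\perp(r)=\int_r^\infty e^{(r'-r)D}(b\chi)_\perp(r')\,dr' .
\end{equation}
On the complement of $v$ the eigenvalues of $D$ have real part at most $-c\cosh(\re\theta)$. Hence $|\chi_\perp|\le Ce^{\re\theta}$. Moreover $\pr{v^*}{w_tv}=0$, because $\fh$ is orthogonal to $\fh'$. The estimate follows. For $\re\theta\ge0$ we use the gauge transformation $e^w$ instead.

On an infinite side the line can be moved arbitrarily far from the vertices, so $T=1$. Continuity follows from Proposition \ref{exist} and the uniformity of these bounds.
\end{proof}

\section{Lie-theoretic description of the Stokes data}\label{lie}

In this section we show that the transmission coefficients satisfy a closed system of functional equations, and that they contain the Stokes multipliers.

\subsection{Reflection and transmission}

Fix $k$ and take $\theta=x-\I k\eta$ with $x$ real. The horizontal direction is then admissible for $\psi_{j,k}$ when $j\notin J_k$. When $i\in J_k$ it is admissible for both $\psi_{i,k-1}$ and $\psi_{i,k+1}$. The two mixed pairings are the reflection coefficients.

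\begin{lm}\label{reflection}
Let $i\in J_k$ and $\theta=x-\I k\eta$. On $U_m$ we have
\begin{align*}
\pr{\psi^*_{i,k+1}}{\psi_{i,k-1}}&=T_{i,m-1}(x+\I\delta_m)&&\text{if $t_m$ is centred at }a_m,\\
\pr{\psi^*_{i,k-1}}{\psi_{i,k+1}}&=T_{i,m+1}(x-\I\delta_{m+1})&&\text{if $t_m$ is centred at }a_{m+1}.
\end{align*}
\end{lm}

\begin{proof}
For the first formula, let $\hat\psi,\hat\psi^*$ denote the solutions for $U_{m-1}$, with $t_{m-1}$ centred at $a_m$. Put $\theta'=\theta+\I(\delta_m+\eta)$.

The ray from $a_m$ with direction $-\eta$ in $H_m^+$ has direction $\delta_m$ in $H_{m-1}^+$. By (\ref{charts}), (S2) and uniqueness, the continuation of $\psi_{i,k-1}(\theta)$ to $U_{m-1}$ through $X^+$ is $\hat\psi_{i,k-1}(\theta')$. The route from $\gamma_m$ to $\gamma_{m-1}$ through $X^-$ differs from this one by an anticlockwise turn around $a_m$. By Lemma \ref{monodromy}, continuation through $X^-$ therefore gives $P_0^{-1}\hat\psi_{i,k-1}(\theta')$.

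In the same way, using the ray opposite to the direction $\eta$, the continuation of $\psi^*_{i,k+1}(\theta)$ through $X^-$ is $\hat\psi^*_{i,k+1}(\theta'-2\I\eta)$. By (\ref{cyclic}) this equals $\hat\psi^*_{i,k-1}(\theta')P_0$. The pairing is thus $T_{i,m-1}(\theta'+\I(k-1)\eta)=T_{i,m-1}(x+\I\delta_m)$.

For the second formula use the solutions for $U_{m+1}$, and put $\theta''=\theta-\I(\delta_{m+1}+\eta)$. Through $X^+$ the solution $\psi_{i,k+1}(\theta)$ continues to $\hat\psi_{i,k+1}(\theta'')$. This time the route through $X^+$ is the anticlockwise one, so through $X^-$ we obtain $P_0\hat\psi_{i,k+1}(\theta'')$. Through $X^-$ the solution $\psi^*_{i,k-1}(\theta)$ continues to $\hat\psi^*_{i,k-1}(\theta''+2\I\eta)=\hat\psi^*_{i,k+1}(\theta'')P_0^{-1}$. The pairing is $T_{i,m+1}(\theta''+\I(k+1)\eta)$, as stated.
\end{proof}

\begin{thm}\label{Tsystem}
For every finite side $\gamma_m$, every $i$, and all $x\in\bR$,
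\begin{multline*}
T_{i,m}(x+\I\eta)\,T_{i,m}(x-\I\eta)=\prod_jT_{j,m}(x)^{N_{ij}}\\
+e^{-2R_i\ell_m\cosh x}\,T_{i,m-1}(x+\I\delta_m)\,T_{i,m+1}(x-\I\delta_{m+1}).
\end{multline*}
\end{thm}

\begin{proof}
Choose $k$ with $i\in J_k$, put $\theta=x-\I k\eta$, and centre $t_m$ at $a_m$. Apply (\ref{FZ}) to
\[
g=(\Psi^{\tau_-}n_{k-1})^{-1}\Psi^{\tau_+}n_{k-1},
\]
and let $\tau_\pm$ tend to the two ends of a horizontal line through $\gamma_m$. We have $n_{k-1}\bar s_iv_i=n_{k+1}v_i$, and $n_{k-1}v_j=n_kv_j$ for $j\notin J_k$; similarly for the duals. Lemma \ref{Jost} therefore gives
\[
T_{i,m}(x-\I\eta)T_{i,m}(x+\I\eta)-\pr{\psi^*_{i,k+1}}{\psi_{i,k-1}}\pr{\psi^*_{i,k-1}}{\psi_{i,k+1}}=\prod_jT_{j,m}(x)^{N_{ij}} .
\]
By (\ref{weights}), the last pairing on the left is $\exp(-\beta_{i,k}(E(\I\ell_m,\theta)))$ times its value in the coordinate centred at $a_{m+1}$. By Lemma \ref{PF},
\begin{equation}\label{period}
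\beta_{i,k}\big(E(\I r,x-\I k\eta)\big)=2R_i\,r\cosh x\qquad(r\in\bR).
\end{equation}
Lemma \ref{reflection} completes the proof.
\end{proof}

\subsection{The Steinberg cross-section}

Let $p$ be aligned. Centre the coordinate $t$ of $U_0$ at $a_1$, and continue it to the universal cover of a neighbourhood of $z=\infty$. There $t\sim\text{const}\cdot z^{1+d/s}$, so each value of $\arg t$ is the axis of a half-plane without vertices. By Lemma \ref{Jost} and (S2), $\psi_{i,k}$ and $\psi^*_{i,k}$ extend to entire functions of $\theta$. They are normalized along $\arg t=\im\theta+k\eta$ and $\arg t=\im\theta+k\eta-\pi$ respectively.

\begin{pro}\label{Stokes}
For each $k$ and $\theta$ there is a unique $G$-valued solution $\Psi_k$ with $\Psi_kv_i=\psi_{i,k'}$ and $v_i^*\Psi_k^{-1}=\psi^*_{i,k'}$ for all $i$, where $k'\in\{k,k+1\}$ is such that $i\notin J_{k'}$. The functions $T_{i,1}$ are entire, and
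\[
\Psi_k=\Psi_{k-1}\prod_{i\in J_k}\mathsf x_i\big(T_{i,1}(\theta+\I k\eta)\big)\,\bar s_i .
\]
\end{pro}

\begin{proof}
Take a ray with $\arg t-\im\theta\in[k\eta,(k+1)\eta]$. By Lemma \ref{Jost}, the tuple $(\psi_{i,k'})_i$ is a limit of $G$-translates of $(v_i)_i$. No entry vanishes, and the flag manifold is compact, so the tuple is itself a $G$-translate. The same applies to the duals. The pairings $\pr{\psi^*_{i,k'}}{\psi_{i,k'}}$ equal $1$, since $T_{i,0}=1$. The Gauss decomposition now gives a unique $\Psi_k$. It is holomorphic in $\theta$, as $h\mapsto(hv_i,v_i^*h^{-1})_i$ is an embedding of $G$.

It suffices to prove the formula for $\theta=x-\I k\eta$. The element $g=\Psi_{k-1}^{-1}\Psi_k$ fixes $v_j$ and $v_j^*$ for all $j\notin J_k$. It therefore lies in the product of the copies of $SL_2\bC$ indexed by $J_k$.

Let $t=-\I r$ tend to infinity along $\gamma_0$. The bounds in the proof of Lemma \ref{Jost} show that $\Psi_kn_k^{-1}e^{E}\to1$ and $\Psi_{k-1}n_{k-1}^{-1}e^{E}\to1$. Hence
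\[
e^{-E}\,n_{k-1}(g\sigma_k^{-1})n_{k-1}^{-1}\,e^{E}\to1 .
\]
By (\ref{period}), $n_{k-1}\beta_i=-\beta_{i,k}$ takes the value $2R_ir\cosh x\to+\infty$ on $E$. This forces $g\sigma_k^{-1}=\prod_{i\in J_k}\mathsf x_i(c_i)$ for some $c_i$. Finally $c_i=\Delta_i(g)=\pr{\psi^*_{i,k-1}}{\psi_{i,k+1}}=T_{i,1}(x)$, by Lemma \ref{reflection}.
\end{proof}

Thus $\Psi_kn_k^{-1}$ are the canonical solutions at $z=\infty$, and the values $T_{i,1}(\theta+\I k\eta)$ are all the Stokes multipliers. The product $\Psi_0^{-1}\Psi_2$ lies in the Steinberg cross-section
\[
\St(c)=g_1(c)g_2(c),\qquad g_k(c)=\prod_{i\in J_k}\mathsf x_i(c_i)\bar s_i\qquad(c\in\bC^l).
\]
It plays the role of the partial monodromy $M^{(0)}$ of \cite{GH}.

\section{Computation of the Stokes data}\label{tba}

\subsection{The TBA equations}

Put
\[
K(\theta)=\frac{s}{4\pi\cosh(s\theta/2)} .
\]
Its Fourier transform is $1/(2\cosh\eta\omega)$; in particular $\int K=\frac12$. Let $L=(L_{i,m})$ be a family of bounded continuous functions on $\bR$, indexed by the nodes and the finite sides. Then $f=K*L$ is holomorphic for $|\im\theta|<\eta$. For a finite chain we put $f_{i,0}=f_{i,d}=0$. Define
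\begin{gather*}
(\cA L)_{i,m}(x)=\sum_jN_{ij}f_{j,m}(x),\\
(\cB L)_{i,m}(x)=f_{i,m-1}(x+\I\delta_m)+f_{i,m+1}(x-\I\delta_{m+1}),\\
Y_{i,m}=\exp\big(-2R_i\ell_m\cosh x+(\cB L-\cA L)_{i,m}\big),\\
\Phi(L)=\cA L+\log(1+Y),
\end{gather*}
using the principal branch. The {\em TBA equations} are $L=\Phi(L)$. When all $\delta_m=0$ they are the equations (\ref{introTBA}) for $T=e^f$. Our main result is:

\begin{thm}\label{main}
Let $X$ be a chain surface which satisfies one of the following conditions.

{\em(a)} All $\delta_m$ are zero.

{\em(b)} $X$ is periodic with period $1$.

{\em(c)} $X$ is finite and all $|\delta_m|\le\delta_*$, where $\delta_*>0$ depends only on $\fg$ and $d$.

{\em(d)} All $\ell_m$ are sufficiently large, in terms of $\fg$, $B$ and the $\delta_m$.

\noindent Then the $T_{i,m}$ have no zeros in $\Sigma$. The iterates $\Phi^n(0)$ converge uniformly to a solution $L$ of the TBA equations, and
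\[
T_{i,m}=\exp(K*L_{i,m})\qquad\text{for }|\im\theta|<\eta .
\]
\end{thm}

No restriction is placed on the lengths in (a), (b), (c). By Example \ref{poly}, condition (c) holds on an open cone of polynomials which contains all those with simple real zeros. By Proposition \ref{Stokes}, the theorem determines their Stokes data.

For the proof we need two lemmas about $\Phi$. Suppose that
\begin{equation}\label{narrow}
\sup|\im(\cB L-\cA L)|<\pi/2 .
\end{equation}
Then $\re Y\ge0$, and $\arg(1+Y)$ lies between $0$ and $\arg Y$. Hence, componentwise,
\begin{equation}\label{pointwise}
\begin{gathered}
|\im\Phi(L)|\le\max(|\im\cA L|,|\im\cB L|),\\
\re\cA L\le\re\Phi(L)\le\max(\re\cA L,\re\cB L)+\log2 .
\end{gathered}
\end{equation}

\begin{lm}\label{real}
In cases {\em(a)} and {\em(b)}, let $L$ be a fixed point of $\Phi$ which vanishes at infinity and satisfies (\ref{narrow}). Then $L$ is real, $L\ge0$, and $\Phi^n(0)\to L$ uniformly.
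\end{lm}

\begin{proof}
In these cases $\cA$ and $\cB$ have positive kernels; for (b) note that $K(x+\I\delta)+K(x-\I\delta)>0$. Use the norm $\sup|L_{i,m}|/M_i$. By Lemma \ref{PF}, $\|\cA\|\le\cos\eta$, while the kernel of $\cB$ has total mass at most $1$.

Suppose that $h\ge0$ is continuous, vanishes at infinity, and satisfies $h\le\max(\cA h,\cB h)$. At a positive maximum of $h_{i,m}/M_i$, both averages would be strictly smaller than $h_{i,m}$. Hence $h=0$. Applying this to $h=|\im L|$, we see from (\ref{pointwise}) that $L$ is real. Since $L-\cA L\ge0$ and $\|\cA\|<1$, we have $L\ge0$.

On real functions $\Phi$ is order preserving, and
\begin{equation}\label{Lip}
|\Phi(L)-\Phi(L')|\le\max(\cA|L-L'|,\cB|L-L'|).
\end{equation}
So $\Phi^n(0)$ increases to a continuous fixed point $L'$ with $0\le L'\le L$. Taking $h=L-L'$ gives $L'=L$. The convergence is uniform by Dini's theorem.
\end{proof}

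\begin{lm}\label{complex}
For finite chains there are $\delta_*,C>0$, depending only on $\fg$ and $d$, with the following property. If all $|\delta_m|\le\delta_*$, then any bounded fixed point $L$ of $\Phi$ satisfying (\ref{narrow}) has $|L|\le C$ and $|\im(\cB L-\cA L)|\le\pi/4$, and $\Phi^n(0)\to L$ uniformly.
\end{lm}

\begin{proof}
Use the norm $\sup|L_{i,m}|/(M_i\sin\frac{\pi m}{d})$. Let $\cB_0$ be the operator $\cB$ for $\delta=0$. Then $\cA$ and $\cB_0$ are real and have norm at most $\kappa=\max(\cos\eta,\cos\frac\pi d)<1$. Given $\epsilon>0$, we have $\|\cB-\cB_0\|\le\epsilon$ when $\delta_*$ is small. Under (\ref{narrow}), the inequalities (\ref{pointwise}) give
\begin{align*}
\|\re\Phi(L)\|&\le\kappa\|\re L\|+\epsilon\|L\|+C_0,\\
\|\im\Phi(L)\|&\le\kappa\|\im L\|+\epsilon\|L\| ,
\end{align*}
with $C_0$ independent of the lengths. Take $\epsilon\le(1-\kappa)/4$, and put
\[
r=\frac{2C_0}{1-\kappa},\qquad
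\mathcal S=\Big\{L:\ \|\re L\|\le r,\ \ \|\im L\|\le\frac{4\epsilon r}{1-\kappa}\Big\}.
\]
Adding the two inequalities shows that a fixed point as in the statement has $\|L\|\le r$. The second inequality then shows that it lies in $\mathcal S$.

On $\mathcal S$ we have $|\im(\cB L-\cA L)|\le C_1\epsilon$, with $C_1$ independent of $\epsilon$ and of the lengths. Choose $\epsilon$ so that $C_1\epsilon\le\pi/4$. The two inequalities then show that $\Phi(\mathcal S)\subset\mathcal S$. The derivative of $\Phi$ is $(\cA+Y\cB)/(1+Y)$, whose norm on the convex set $\mathcal S$ is at most $(\kappa+\epsilon)/\cos(C_1\epsilon/2)$. For small $\epsilon$ this is less than $1$. So $\Phi$ is a contraction of $\mathcal S$, which contains $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Say that $X$ is {\em good} if the $T_{i,m}$ have no zeros in $\Sigma$, they have continuous logarithms $f_{i,m}$ on $\Sigma$ which vanish at both ends, and
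\[
\sup_{i,m,x}\Big|\im\Big(f_{i,m-1}(x+\I\delta_m)+f_{i,m+1}(x-\I\delta_{m+1})-\sum_jN_{ij}f_{j,m}(x)\Big)\Big|<\frac\pi2 .
\]

Suppose $X$ is good, and put $L(x)=f(x+\I\eta)+f(x-\I\eta)$. By Proposition \ref{WKB}, $f$ decays exponentially in $\Sigma$. Taking Fourier transforms and shifting contours gives $f=K*L$. Thus (\ref{narrow}) holds, and Theorem \ref{Tsystem} reads $e^{L}=e^{\cA L}(1+Y)$. Both $L-\cA L$ and $\log(1+Y)$ are continuous and vanish at infinity. It follows that $L=\Phi(L)$.

When the lengths are large, Proposition \ref{WKB} shows that $X$ is good and that $L$ is small. On the unit ball of the norm used in Lemma \ref{real}, $Y$ is then uniformly small. Since $\|\cA\|\le\cos\eta$, the map $\Phi$ is a contraction of that ball. This proves (d).

In the other cases, let $X_\varrho$ be $X$ with all lengths multiplied by $\varrho>0$. The set of $\varrho$ for which $X_\varrho$ is good contains all large $\varrho$. It is open, by the continuity in Proposition \ref{WKB}. We claim that it is closed in $(0,\infty)$.

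Let $\varrho_n\to\varrho$ with each $X_{\varrho_n}$ good. The functions $T^{(n)}$ converge uniformly on $\Sigma$ to the functions $T$ of $X_\varrho$. These are not identically zero, so by Hurwitz's theorem they have no zeros in the interior of $\Sigma$. By Lemma \ref{real} or Lemma \ref{complex},
\[
\big|T^{(n)}_{i,m}(x+\I\eta)\,T^{(n)}_{i,m}(x-\I\eta)\big|=e^{\re L^{(n)}_{i,m}(x)}\ge e^{-C},
\]
with $C$ independent of $n$. So there are no zeros on the boundary either. The logarithms therefore converge uniformly on $\Sigma$. By the same lemmas, the supremum in the definition of goodness is at most $\pi/4$ for each $n$, hence also in the limit. This proves the claim.

Thus $X=X_1$ is good, and the same lemmas give $\Phi^n(0)\to L$.
\end{proof}

The equations can be put in the form used in \cite{GMN1}, with one contour for each ray of the Coxeter Plane and one term for each root. Write $\Lambda=\log(1+Y)$.

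\begin{pro}\label{GMN}
In the situation of Theorem \ref{main}, put
\[
F_m(\theta)=-\frac1{4\pi\I}\sum_{k=1}^{2s}\sum_{i\in J_k}\beta_{i,k}^\vee
\int_{\bR}\coth\frac{x-\theta-\I k\eta}{2}\,\Lambda_{i,m}(x)\,dx\ \in\fh' .
\]
Then $\log T_{i,m}(\theta+\I k\eta)=\mu_{i,k}(F_m(\theta))$ for $i\notin J_k$ and $|\im\theta+k\eta|<\eta$.
\end{pro}

\begin{proof}
On each strip $k\eta<-\im\theta<(k+1)\eta$, the asserted formulae prescribe the values of the fundamental weights of $\mathcal C_k$. They therefore define a piecewise holomorphic $\fh'$-valued function. It is $2\pi\I$-periodic and vanishes as $\re\theta\to\pm\infty$. By (\ref{weights}) and $L=\cA L+\Lambda$, its value just below $x-\I k\eta$ exceeds its value just above by $\sum_{i\in J_k}\beta^\vee_{i,k}\Lambda_{i,m}(x)$. The function $F_m$ has the same period and the same jumps. It also vanishes at both ends, since $\sum_k\beta^\vee_{i,k}=0$. By Liouville's theorem the two functions agree.
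\end{proof}

\begin{ex}\label{qft}
Let $X$ have period $1$, with data $\ell>0$ and $|\delta|<\eta$. It is a cylinder with one vertex and two conical ends. Eliminating $L$ gives
\[
-\log Y_i=2R_i\ell\cosh x-\sum_j\varphi_{ij}*\log(1+Y_j),
\]
where the kernel has Fourier transform
\[
\hat\varphi(\omega)=1-4\sinh\tfrac{(\eta+\delta)\omega}2\,\sinh\tfrac{(\eta-\delta)\omega}2\ \big(2\cosh\eta\omega-N\big)^{-1}.
\]
For simply laced $\fg$ these are the ground state TBA equations of quantum affine Toda field theory \cite{FKS}. The effective coupling is $1+\delta/\eta\in(0,2)$, and $2R_i\ell$ is the $i$-th mass times the circumference. By Theorem \ref{main}(b), the transmission coefficients of the classical equation solve them for all couplings and all circumferences. This is the higher rank version of the sinh-Gordon correspondence of \cite{LZ}.
\end{ex}

\subsection{The area}

Up to a constant factor, $W(w)\,dA$ is the area form of the minimal surface defined by $w$, where $dA$ is the flat area form.

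\begin{thm}\label{area}
In the situation of Theorem \ref{main},
\begin{multline*}
\int_X\big(W(w)-s\big)\,dA=\frac{\pi d\,B(x_0,x_0)}{2s(s+1)}\\
+\frac s{2\pi}\sum_{i,m}\frac{R_i\ell_m}{B(\alpha_i,\alpha_i)}\int_{\bR}\cosh x\,\log\big(1+Y_{i,m}(x)\big)\,dx ,
\end{multline*}
where $m$ runs over the finite sides of $X$.
\end{thm}

\begin{proof}
By (\ref{Toda}) the form $\Theta=(W-s)d\bar t+2B(w_t,w_t)dt$ is closed. Let $\Theta_m$ be its integral along the perpendicular bisector of $\gamma_m$, from left to right in the coordinate $t_m$.

The bisectors cut $X$ into $d$ pieces, each containing one vertex. With $t$ centred at that vertex, $t\Theta$ is single-valued on the piece, and $d(t\Theta)=-2\I(W-s)dA$. Near the vertex, $w\sim x_0\log|t|/(s+1)$. The integral of $t\Theta$ over a small circle therefore tends to $\I\pi B(x_0,x_0)/(s(s+1))$. The two sides of the $m$-th bisector together contribute $-\I\ell_m\Theta_m$. By Stokes' theorem and (\ref{decay}),
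\begin{equation}\label{Pohozaev}
\int_X(W-s)\,dA=\frac{\pi d\,B(x_0,x_0)}{2s(s+1)}+\frac12\sum_m\ell_m\Theta_m .
\end{equation}

Next we take $\phi=0$ and $\theta=x-\I k\eta$ in (\ref{b}) and (\ref{Volterra}), and let $x\to-\infty$. Let $y\perp\fh'$ be defined by $[E_-,y]=w_t$, so that $w_tv=(E_--Z(\mu))yv$. The second formula of (\ref{Volterra}) shows that $e^{-\theta}\chi_\perp\to-2yv$ boundedly. Since $\pr{v^*}{[E_-,y^2]v}=0$, we have $2\pr{v^*}{w_tyv}=\pr{v^*}{[w_t,y]v}$. Hence
\[
e^{-\theta}(T-1)\to\int\pr{v^*}{\zeta v}\,dr,\qquad\zeta=\big(\Ad(e^{-2w})-1\big)E_+-2[w_t,y].
\]
Now $\Ad(P_0)\zeta=e^{2\I\eta}\zeta$, so the projection of $\zeta$ to $\fh'$ is $B(\zeta,E_-)E_+/s$. Also $B(\zeta,E_-)=W-s+2B(w_t,w_t)$. The limit is therefore $\mu(E_+)\Theta_m/s$.

This holds for every $\mu=\mu_{i,k}$. By Proposition \ref{GMN}, the coefficient of $e^\theta$ in $F_m$ at $\re\theta=-\infty$ is thus $\Theta_mE_+/s$. We read off the same coefficient from the definition of $F_m$, and pair it with $E_-$ using Lemma \ref{PF}. The result is
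\[
\Theta_m=\frac s\pi\sum_i\frac{R_i}{B(\alpha_i,\alpha_i)}\int_{\bR}e^{-x}\Lambda_{i,m}(x)\,dx .
\]
The iteration preserves the condition $L(-x)=\overline{L(x)}$, so $\Lambda$ satisfies it too. Substituting in (\ref{Pohozaev}) and taking real parts gives the theorem.
\end{proof}

\subsection{Return to the tt*-Toda equations}

For $p=z^d$ the solution $w$ is radial, by uniqueness. It solves the tt*-Toda equations, with $w\sim\frac{d}{s+d}x_0\log|t|$ at the origin.

\begin{cor}\label{monomial}
Let $d\ge2$. The system
\begin{equation}\label{Q}
Q_{i,m}^2=\prod_jQ_{j,m}^{N_{ij}}+Q_{i,m-1}Q_{i,m+1}\qquad(0<m<d)
\end{equation}
has a unique positive solution with $Q_{i,0}=Q_{i,d}=1$. The Stokes multipliers of $p=z^d$ are the constants $Q_{i,1}$, and $\St(Q_{1,1},\dots,Q_{l,1})$ is conjugate to $h_d=\exp\big(2\pi\I x_0/(s+d)\big)$.
\end{cor}

\begin{proof}
Put all $\ell_m=\delta_m=0$. By (\ref{Lip}), $\Phi$ is a contraction on real bounded functions, in the norm of Lemma \ref{complex}. It commutes with translations, so its unique fixed point is constant. Constant real fixed points correspond to positive solutions $Q=e^{L/2}$ of (\ref{Q}).

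Let polynomials with simple real zeros tend to $z^d$. By Lemma \ref{complex} their functions $K*L$ are uniformly bounded and equicontinuous on $\bR$. Any limit gives a fixed point for $\ell=0$, so $T_{i,m}\to Q_{i,m}$ on $\bR$. By Proposition \ref{exist} and Lemma \ref{Jost}, the solutions $\Psi_k$ converge to the corresponding solutions for $z^d$. Hence $\Psi_0^{-1}\Psi_2=\St(Q_{1,1},\dots,Q_{l,1})$ for $z^d$.

The rotation of $z$ through $2\pi/(s+d)$ multiplies $t$ by $e^{2\I\eta}$. By (S1), (S2) and (\ref{nk}), the operation $\Psi(t)\mapsto P_0\Psi(e^{2\I\eta}t)$ preserves solutions and takes $\Psi_2$ to $\Psi_0$. In the smooth gauge of Lemma \ref{monodromy}, it multiplies the value of a solution at $z=0$ by
\[
P_0\exp\Big(-\frac{2\pi\I d\,x_0}{s(s+d)}\Big)=h_d .
\]
So $\Psi_0^{-1}\Psi_2$ is conjugate to $h_d^{-1}$, and this is conjugate to $h_d$.
\end{proof}

This conjugacy class agrees with the one found in \cite{GH} for the same asymptotics. The new information is the positivity and the truncation at $m=d$.

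\begin{ex}
Let $\fg=\mathfrak{sl}_3\bC$ with the trace form, and let $d=2$. Both transmission coefficients equal one function $T$, and
\[
T(x+\tfrac{\pi\I}3)\,T(x-\tfrac{\pi\I}3)=T(x)+e^{-2\sqrt3\,\ell\cosh x}.
\]
As the two zeros collide, $T$ tends to the golden ratio, which corresponds to the regular pentagon of \cite{DW}.
\end{ex}

Now let $\fg$ be simply laced. Let $\ch_{i,m}$ be the $G$-character of the Kirillov--Reshetikhin module with highest weight $m\varpi_i$. Nakajima \cite{Na} proved that these characters satisfy the equations (\ref{Q}) for all $m\ge1$, with $\ch_{i,0}=1$. He also proved that $e^{-m\varpi_i}\ch_{i,m}$, a polynomial in the $y_j=e^{-\beta_j}$ with constant term $1$, converges as a formal power series when $m\to\infty$.

The numbers $\ch_{i,m}(h_d)$ are the quantum dimensions at level $d$. The following statement is part of a conjecture of Kirillov and Kuniba--Nakanishi--Suzuki (see \cite{KNS}, section 14). It was known in types $A$, $D$ \cite{Lee} and $E_6$ \cite{Gl}, with partial results for $E_7$ and $E_8$ in \cite{Gl}.

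\begin{cor}\label{KNS}
For simply laced $\fg$ and $0\le m\le d$ we have $\ch_{i,m}(h_d)=Q_{i,m}$. In particular these numbers are positive, they are symmetric under $m\mapsto d-m$, and $\ch_{i,d}(h_d)=1$.
\end{cor}

\begin{proof}
For $i\in J_k$ put $D_{i,m}(c)=\Delta_i\big((g_kg_{k+1})^m\big)$. Then $D_{i,0}=1$ and $D_{i,1}=c_i$. The element $g_{k+1}$ fixes $v_i$ and $v_i^*$, while
\[
g_kv_i=c_iv_i+\bar s_iv_i,\qquad v_i^*g_k=c_iv_i^*-v_i^*\bar s_i^{-1}.
\]
Applying (\ref{FZ}) to $g_{k+1}g_{k+2}\cdots g_{k+2m-1}$, we find that the $D_{i,m}$ satisfy (\ref{Q}) for all $m\ge1$.

By Steinberg (\cite{St}, section 7), the trace of $\St(c)$ in $V_i$ is $c_i$ plus a combination of monomials $\prod c_j^{\nu_j}$ with $\sum\nu_j\varpi_j<\varpi_i$. Hence the $c_i$ and $D_{i,m}$ may be regarded as class functions on $G$, and $e^{-\varpi_i}c_i$ is a polynomial in $y$ with constant term $1$. The functions $\bar D_{i,m}=e^{-m\varpi_i}D_{i,m}$ satisfy
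\begin{equation}\label{Qbar}
\bar D_{i,m}^2=\bar D_{i,m-1}\bar D_{i,m+1}+y_i^m\prod_j\bar D_{j,m}^{N_{ij}} .
\end{equation}
By induction they are all power series in $y$ with constant term $1$.

By the Cayley--Hamilton theorem, $\bar D_{i,m}$ satisfies a linear recurrence in $m$ whose characteristic roots are $e^{\nu-\varpi_i}$, for $\nu$ a weight of $V_i$. One root is $1$, and the others are nonconstant monomials in $y$. Hence $\bar D_{i,m+1}-\bar D_{i,m}\to0$ as a formal power series, and $\bar D_{i,m}$ converges.

There is only one convergent solution of (\ref{Qbar}) with constant terms $1$ and $\bar D_{i,0}=1$. Indeed, given two, consider the lowest degree in which any of their logarithms differ. By (\ref{Qbar}) the differences in that degree are linear in $m$. They vanish at $m=0$ and converge, so they are zero.

Thus $D_{i,m}=\ch_{i,m}$. Evaluating at $c_i=Q_{i,1}$, and using Corollary \ref{monomial} and the recursion (\ref{Q}), gives $\ch_{i,m}(h_d)=Q_{i,m}$ for $m\le d$. The symmetry follows from the uniqueness of the positive solution.
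\end{proof}

\appendix
\section{Existence and decay}\label{pde}

We prove Proposition \ref{exist}. Results of this kind are known in many cases (see \cite{DW}, \cite{Ev}, \cite{LM}), and we include a short argument valid for every $\fg$.

The function $W$ is convex, with a nondegenerate minimum $W(0)=s$, and it grows exponentially in all directions. Hence
\[
B(\nabla W(w),w)\ge W(w)-s\ge c\,(|w|^2+|w|^4).
\]
For any solution of (\ref{Toda}), $h=|w|^2$ therefore satisfies $\Delta h\ge2c(h+h^2)$.

A point at distance $\rho$ from the vertices is the centre of an immersed flat disc of radius $\rho$. For a suitable constant $C_1$, the function $C_1\rho^2/(\rho^2-|t|^2)^2$ is a supersolution on this disc and is infinite on its boundary. So $h\le C_1/\rho^2$ at the centre. If $\rho\ge2$, it follows that $h\le C_1$ on the concentric disc of radius $\rho-1$. Comparison with the radial solution of $\Delta h=2ch$ gives exponential decay in $\rho$. Interior elliptic estimates then give (\ref{decay}).

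In a conformal coordinate the equation for $u$ is
\[
4u_{z\bar z}=\nabla W_p(u),\qquad W_p(u)=\sum_{i\ge1}q_ie^{-2\alpha_i(u)}+|p|^2e^{-2\alpha_0(u)} .
\]
Here $W_p$ is smooth in $z$ and convex in $u$. Hence $\Delta_z|u|\ge-|\nabla W_p(0)|$ in the sense of distributions. So $|u|$ is bounded on a disc containing vertices in terms of its values on the boundary circle, which have just been bounded.

Exhaust $X$ by compact domains, and solve the Dirichlet problem with $w=0$ on the boundary of each by minimizing the corresponding convex functional. The minimizers are smooth, by the Moser--Trudinger inequality and elliptic regularity. The above bounds apply to them on compact subsets, so a subsequence converges to a solution on $X$.

The difference of two solutions is smooth on $X$. Its squared norm is subharmonic by convexity, and it tends to zero at infinity by (\ref{decay}). It therefore vanishes. Finally, all the bounds are locally uniform in the scale and in the coefficients of $p$, so continuity follows from uniqueness. \qed

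\end{document}
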